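\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\renewcommand{\d}{\partial}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\large\bfseries LAYERED STRUCTURES AND THE INVISCID LIMIT FOR NON-HOMOGENEOUS INCOMPRESSIBLE FLUIDS}
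\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small We justify the inviscid limit for the incompressible Navier--Stokes system with variable density and viscosity, in any dimension $N\geq2$, for data which are analytic along a family of hypersurfaces and only bounded and measurable across them. The result is local in time. It needs no smallness assumption, and it allows gravity and a no-slip wall. In particular, the flow of two viscous fluids with arbitrary densities and viscosities, separated by an analytic graph, converges to the inviscid Rayleigh--Taylor flow. The same estimate shows that the two-layer model is the limit of continuously stratified flows, whatever the relation between the viscosity and the thickness of the transition layer.}

\section{Introduction}

The subject of this paper is the limit $\nu\to0$ in the system
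\begin{equation}\label{eq:NS}
\left\{\begin{array}{l}
\d_t\rho+u\cdot\nabla\rho=0,\qquad \d_t\mu+u\cdot\nabla\mu=0,\\[1ex]
\rho\,(\d_tu+u\cdot\nabla u)-\nu\div(2\mu\,Du)+\nabla\Pi=-g\rho\,e_N,\\[1ex]
\div u=0.
\end{array}\right.
\end{equation}
The unknowns are the density $\rho>0$, the viscosity coefficient $\mu>0$, the velocity $u$ and the pressure $\Pi$. The matrix $Du$ is the symmetric part of $\nabla u$, and $g\in\R$ is the gravity. A law $\mu=\mu(\rho)$ is a particular case.

\medskip
The basic example is that of two immiscible fluids without surface tension, for which $\rho$ and $\mu$ take two values. For fixed $\nu>0$, weak solutions were constructed by Lions \cite{Li}. The regularity of the interface was studied by Paicu and Zhang \cite{PZ}, by Gancedo and Garc\'ia-Ju\'arez \cite{GG} and by Liao and Zimmermann \cite{LZ}, with estimates which degenerate as $\nu\to0$. For $\nu=0$ the two fluids slide on each other, and one finds the Rayleigh--Taylor problem. It is ill-posed in Sobolev spaces (see \cite{Eb} and the survey \cite{BL}). For analytic data it was solved locally in time by Sulem and Sulem \cite{SS}, after the work \cite{SSBF} on equal densities.

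It is natural to ask whether this solution is the limit of the viscous ones. The energy inequality cannot decide the matter, since even a flat interface may generate infinitely many admissible inviscid solutions (see \cite{Sz}, \cite{GKS}). A companion question is whether the two-layer solution is the limit of flows whose density varies continuously across a thin layer. For fluids of different densities both questions were, to our knowledge, open.

The closest results we know concern a single homogeneous fluid. Benedetto and Pulvirenti \cite{BP}, Caflisch, Lombardo and Sammartino \cite{CLS}, and Enciso, Fern\'andez and Meyer \cite{EFM1}, \cite{EFM2} obtained analytic vortex sheets as limits of thin inviscid layers. Viscous layers were analysed by asymptotic expansions in \cite{CS}; see also the survey \cite{MM}. Near a no-slip wall, the inviscid limit for analytic data is due to Sammartino and Caflisch \cite{SC}, and direct proofs were given in \cite{NN}, \cite{KVW}. Masmoudi and Rousset \cite{MR} treated one fluid with a free surface, where the viscous layer is weaker. For rough shear flows, the limit was identified by Bardos, Titi and Wiedemann \cite{BTW}.

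We answer both questions in a class which is much larger than that of interfaces. We assume that the fluid is foliated by graphs, that $\rho_0$, $\mu_0$ and $u_0$ are analytic along each leaf, and that they are merely bounded and measurable from one leaf to another. Thus the jumps may be dense, and neither $\nabla\rho_0$ nor the vorticity has to be a measure. No boundary layer expansion is available for such data, and we use none.

Our starting point is Fanelli's work \cite{F} on striated regularity for the density-dependent Euler system, which continues those of Chemin \cite{Ch} and Danchin \cite{Da} on vortex patches. There the pressure equation is solved in $L^2$, where the size of the density variations is irrelevant. Then one differentiates only along vector fields carried by the flow, and recovers the missing $L^\infty$ bound from the equation itself. In \cite{F} the density and the velocity are Lipschitz. We apply the same principle with one derivative less, and to the Stokes resolvent, uniformly in the viscosity (proposition \ref{p:res}).

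Some other ingredients are borrowed as well. Material leaves are the isopycnal coordinates of oceanography (see e.g. \cite{BD}), and foliations by analytic sheets are central in \cite{EFM1}, \cite{EFM2}. The use of normal fluxes as unknowns comes from the theory of laminates \cite{CKV}. Our weighted norms are modelled on those of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}, \cite{Ca}, and the perturbed divergence constraint is handled in the spirit of \cite{DM}.

\medskip
The results are stated in section \ref{s:res}, and section \ref{s:tools} sets up the functional framework. In section \ref{s:prop} we construct solutions on a time interval independent of $\nu$. Section \ref{s:lim} contains the convergence proof. The application to two fluids is given in section \ref{s:two}.

\section{Basic definitions and main results}\label{s:res}

Set $n=N-1$ and $Q=\T^n\times I$, where $I=\R$ or $I=\,]0,+\infty[$. Points of $Q$ are written $(x,r)$, and points of the physical space $(x,y)$. For $f$ on $\T^n$, let $|f|_R$ be the supremum of the modulus of its holomorphic extension to $\{|{\rm Im}\,x|<R\}$. We denote by $\mc L^p_R$ the space of measurable functions on $Q$ such that $r\mapsto|f(\cdot,r)|_R$ belongs to $L^p(I)$.

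We fix a map $\Psi_0(x,r)=(x,\Phi_0(x,r))$, with $\Phi_0$ real, such that
$$
\inf\d_r\Phi_0>0,\qquad \Phi_0=r\ \text{ for large }|r|,\qquad \Phi_0-r,\ \d_r\Phi_0,\ \d_r^2\Phi_0\in\mc L^\infty_R.
$$
The fluid fills $\Omega=\Psi_0(Q)$, and the \emph{leaves} are the graphs $y=\Phi_0(x,r)$. If $I\neq\R$, the leaf $r=0$ is a wall. There we require $u=0$ if $\nu>0$, and that $u$ be tangent if $\nu=0$.

The behaviour at infinity is given by a smooth profile $\bar\Theta(r)=(\bar\rho,\bar\mu,(\bar v,0))$, which is constant for large $r$ and for large $-r$. If there is a wall, we take $\bar v=0$ near $r=0$.

\begin{defin}\label{d:lay}
A datum $(\rho_0,\mu_0,u_0)$ is \emph{layered, of size $K$,} if $\rho_0,\mu_0\geq1/K$, if $u_0$ is divergence-free and tangent to the wall, and if $\Theta_0:=(\rho_0,\mu_0,u_0)\circ\Psi_0$ satisfies
$$
\|\Theta_0\|_{\mc L^\infty_R}+\|\Theta_0-\bar\Theta\|_{\mc L^2_R}\leq K.
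$$
\end{defin}

This is analytic striated regularity with respect to the vector fields $X_j=(e_j,\d_j\Phi_0)$, $1\leq j\leq n$. From now on, constants depend only on $N,g,R,K,\Psi_0,\bar\Theta$. Weak solutions are defined through the conservative form of \eqref{eq:NS}, with compactly supported divergence-free test fields in the momentum equation.

\begin{theo}\label{t:ex}
There are $T_*,R_*,C>0$ with the following property. For every layered datum of size $K$ and every $\nu\in[0,1]$, system \eqref{eq:NS} has a weak solution on $[0,T_*]$, which carries the initial leaves to graphs $y=\Phi(t,x,r)$ with $\d_r\Phi\geq1/C$. If $\Psi=(x,\Phi)$ and $\Theta=(\rho,\mu,u)\circ\Psi$, then $\Theta-\bar\Theta\in\mc C([0,T_*];L^2)$ and
$$
\|(\nabla\Phi,\Theta)(t)\|_{\mc L^\infty_{R_*}}+\|\Theta(t)-\bar\Theta\|_{\mc L^2_{R_*}}+\sqrt{\nu t}\,\|\nabla u(t)\|_{L^2\cap L^\infty}\leq C.
$$
If $\nu=0$, the last term is omitted, $\nabla\Pi$ is bounded, and $(\nabla\Phi,\Theta)$ is Lipschitz in time for the norm of $\mc L^2_{R_*}\cap\mc L^\infty_{R_*}$. The inviscid solution is the only one which has these properties for some $R_*$ and $C$.
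\end{theo}

The speed of convergence is governed by the modulus
$$
\varpi(h):=h+\sup_{|s|\leq h}\Bigl(\int_\R|\Theta_0(\cdot,r+s)-\Theta_0(\cdot,r)|_{R/2}^2\,dr\Bigr)^{1/2},
$$
where $\Theta_0$ is extended by zero beyond the wall. This function is nondecreasing and subadditive. By continuity of translations in $L^2$, it tends to $0$ with $h$ for every layered datum.

\begin{theo}\label{t:lim}
Let $\Theta_0$ and $\Theta_0^\nu$ come from two layered data of size $K$. Let $(\rho,\mu,u)$ be the inviscid solution with the first datum, and $(\rho^\nu,\mu^\nu,u^\nu)$ the solution of theorem \ref{t:ex} with the second datum and viscosity $\nu\in[0,1]$. Set
$$
\mc E(t):=\|\Theta_0^\nu-\Theta_0\|_{\mc L^2_{R/2}}+\varpi(\sqrt{\nu t}).
$$
Then, for $0<t\leq T_*$,
\begin{gather}
\|\Theta^\nu-\Theta\|_{\mc L^2_{R_*}}+\|\Phi^\nu-\Phi\|_{\mc L^\infty_{R_*}}+\sqrt{\nu t}\,\|\nabla u^\nu\|_{L^2}\leq C\,\mc E(t),\label{est:lay}\\
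\|(\rho^\nu-\rho,\,u^\nu-u)\|_{L^2(\Omega)}\leq C\,\varpi(\mc E(t)).\label{est:eul}
\end{gather}
If $\nu\to0$ and $\Theta_0^\nu-\Theta_0\to0$ in $L^2(Q)$, then these quantities tend to $0$ uniformly in time, and $\nu\int_0^{T_*}\|\nabla u^\nu\|_{L^2}^2\,dt\to0$.
\end{theo}

Here is what these statements give for an interface.

\begin{theo}\label{t:two}
Let $I=\R$ and let $\psi_0$ be real-analytic on $\T^n$. In each region $\{\pm(y-\psi_0(x))>0\}$, let $(\rho_0,\mu_0)$ equal a pair of positive constants $(\rho_\pm,\mu_\pm)$, and let $u_0$ be irrotational and real-analytic up to the boundary. Assume that $u_0$ is bounded and divergence-free on $\T^n\times\R$, with zero vertical flux. Then this datum is layered for some $\Psi_0$ with $\Phi_0(\cdot,0)=\psi_0$, and the following holds on $[0,T_*]$.
\begin{itemize}
\item[(i)] For every $\nu\in[0,1]$ the two fluids are separated by the analytic graph of $\psi^\nu=\Phi^\nu(t,\cdot,0)$. The inviscid solution, whose interface we denote by $\psi$, is the classical one: the velocity is irrotational on each side, and the pressure and the normal velocity are continuous.
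\item[(ii)] One has $\|(\rho^\nu-\rho,u^\nu-u)\|_{L^2}\leq C(\nu t)^{1/8}$, $|\psi^\nu-\psi|_{R_*}\leq C(\nu t)^{1/4}$ and
\begin{equation}\label{est:sharp}
\|u^\nu\circ\Psi^\nu-u\circ\Psi\|_{L^2}\leq C(\nu t)^{1/4},\qquad \nu\int_0^t\|\nabla u^\nu\|^2_{L^2}\,ds\leq C(\nu t)^{1/2}.
\end{equation}
If $u_0$ is discontinuous, then for small $t$ both inequalities in \eqref{est:sharp} can be reversed, with another positive constant.
\item[(iii)] For $0<\kappa\leq1$ there are smooth data with a transition layer of thickness $O(\kappa)$ whose solutions exist on $[0,T_*]$ for all $\nu\in[0,1]$. They converge to $(\rho,u)$ in $L^\infty(0,T_*;L^2)$ as $(\kappa,\nu)\to(0,0)$ in any manner.
\end{itemize}
\end{theo}

\begin{rem}
Analyticity along the leaves is the natural assumption, because a jump of the velocity amplifies the tangential frequency $\xi$ at a rate proportional to $|\xi|$. We do not claim that $T_*$ is the full inviscid lifespan, nor that the exponent $1/8$ is optimal. For $\nu>0$ the statements concern the solutions constructed below, and uniqueness among all weak solutions is not discussed.
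\end{rem}

\section{Tools}\label{s:tools}

We write $z=(z',z_N)$ for a vector, $(\nabla z)_{ij}=\d_jz_i$ and $(\div G)_i=\sum_j\d_jG_{ij}$. On $Q$, the last derivative is $\d_N=\d_r$.

\subsection{Scales of analytic functions}

Let $R_0\leq R/2$ and $0<a\leq\min\{1/4,R_0/2\}$; both will be fixed in subsection \ref{ss:stat}. For $0\leq\tau\leq a$ put
$$
\Lambda_\tau(\xi)=e^{\tau|\xi|}(1+a|\xi|)^n,\qquad \|f\|_{\mc H_\tau}=\|\Lambda_\tau(D_x)f\|_{L^2(\T^n)},\qquad L^p_\tau=L^p(I;\mc H_\tau).
$$
The Hilbert space $\mc H_\tau$ is an algebra, uniformly in $\tau$, and $\mc L^p_{R_0}\subset L^p_\tau\subset\mc L^p_\tau$. When $\tau$ is understood, $\|\cdot\|_p$ is the norm of $L^p_\tau$. We shall use the standard inequalities
\begin{equation}\label{est:agmon}
\|\nabla_xf\|_{\mc H_\tau}\leq\frac{\|f\|_{\mc H_{\tau'}}}{\tau'-\tau}\quad(\tau<\tau'),\qquad\qquad \|f\|_\infty^2\leq2\,\|f\|_2\,\|\d_rf\|_2,
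\end{equation}
and the norms
$$
\tn f_\lambda:=\|f\|_2+\lambda\|\nabla_xf\|_2+\lambda^{1/2}\|f\|_\infty,\qquad 0<\lambda\leq1.
$$
Since $\Lambda_\tau$ is even and submultiplicative, multiplication by a function $b(x)$ satisfies
\begin{equation}\label{est:conj}
\|\Lambda_\tau\, b\,\Lambda_\tau^{-1}-b\|_{L^2\to L^2}\leq\sum_\xi|\widehat b(\xi)|\,(\Lambda_\tau(\xi)-1)\leq Ca\,|b|_{R_0},
\end{equation}
with $C$ independent of $a$ and $\tau$. We also need a classical lemma of Gronwall type.

\begin{lemma}\label{l:gron}
Let $\varphi\geq0$ be bounded, and assume that $\varphi(t,\tau)\leq\varphi_0+\frac{L}{\tau'-\tau}\int_0^t\varphi(s,\tau')\,ds$ for $0\leq\tau<\tau'\leq\tau_1$. Then $\varphi(t,\tau)\leq2\varphi_0\tau_1^2\Delta^{-2}$ whenever $\Delta:=\tau_1-\tau-8Lt>0$.
\end{lemma}

\begin{proof}
Let $S$ be the supremum of $\Delta^2\varphi$ on $\{\Delta>0\}$. The choice $\tau'=\tau+\Delta/2$ gives $S\leq\varphi_0\tau_1^2+S/2$.
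\end{proof}

\subsection{Functions of a complex time}

We treat $t\d_t$ as one more tangential vector field. The letter $Z$ stands for any of $\d_1,\dots,\d_n,t\d_t$, and for any norm we set $\|f\|^+=\|f\|+\sum_Z\|Zf\|$. Given $0<\alpha\leq a$ and $0<T\leq1$, define
$$
\vt=(t/T)^{1/2},\qquad \veps=(\nu t)^{1/2},\qquad d=d(t,\tau)=\alpha-\tau-|\arg t|-|\vt|.
$$
For $p\in\{2,\infty\}$, the space $\mc C^p_\gamma$ consists of the functions $f$ which, for each $\tau$, are holomorphic from $\{t\neq0:\ d(t,\tau)>0\}$ to $L^p_\tau$, and for which
$$
\|f\|_{\mc C^p_\gamma}:=\sup_{d>0}\ d^\gamma\,\|f(t)\|^+_{L^p_\tau}<\infty.
$$
Holomorphy in $L^2_\tau$ and local boundedness in $L^\infty_\tau$ imply holomorphy in $L^\infty_\tau$. Note that $\|\vt f\|^+\simeq|\vt|\,\|f\|^+$, and likewise for any power of $t$. Time integrals are taken along the segment $[0,t]$. With $\varsigma=|\vt(s)|$, one has on this segment
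\begin{equation}\label{eq:ray}
d(s,\tau)=d(t,\tau)+|\vt(t)|-\varsigma,\qquad |s|=T\varsigma^2.
\end{equation}
\emph{All the constants below are independent of $T$ and $\nu$.}

\begin{lemma}\label{l:calc}
Let $\beta\geq0$ and $\gamma>0$, $\gamma\neq1$.
\begin{itemize}
\item[(i)] If $f$ is holomorphic and $\|f\|_p\leq d^{-\beta}$, then $\|f\|_{\mc C^p_{\beta+1}}\leq C$. In particular $Z$ maps $\mc C^p_\gamma$ into $\mc C^p_{\gamma+1}$.
\item[(ii)] One has $\|f\|_p\leq C\,d^{-\max\{\gamma-1,0\}}\|f\|_{\mc C^p_\gamma}$.
\item[(iii)] One has $\|\vt^{-1}\int_0^tf\|_{\mc C^p_\gamma}\leq CT\|f\|_{\mc C^p_{\gamma+1}}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), use \eqref{est:agmon} with $\tau'=\tau+d/2$, and Cauchy's formula on a disc of radius $d/4$ in the variable $\log t$.

For (ii), first decrease $\tau$ to $0$, using $\|f\|_{\mc H_\tau}\leq\|f\|_{\mc H_0}+\int_0^\tau\|\nabla_xf\|_{\mc H_{\tau'}}d\tau'$. Then bring $\arg t$ to $0$. Finally, if $|\vt|>\alpha/2$, decrease $\log|t|$ until $|\vt|=\alpha/2$. Along this path $d$ increases with a speed bounded from below, and the norm of $f$ varies at most at the rate $Cd^{-\gamma}\|f\|_{\mc C^p_\gamma}$. At the endpoint $d\geq\alpha/2$. Integration gives (ii).

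For (iii), write $t\d_t\int_0^tf=\int_0^t(f+s\d_sf)\,ds$. By \eqref{eq:ray}, $\int_0^td(s,\tau)^{-\gamma-1}|ds|\leq CT|\vt|\,d^{-\gamma}$.
\end{proof}

An $L^\infty$ bound across the leaves will cost half a tangential derivative. Accordingly, we set
$$
\mf X_\gamma:=\mc C^2_\gamma\cap\mc C^\infty_{\gamma+1/2}\quad\bigl(\gamma=\tfrac14,\tfrac34,\tfrac54\bigr),\qquad
\mf A:=\{f\in\mc C^\infty_{3/4}:\ Zf\in\mc C^2_{5/4}\text{ for all }Z\}.
$$
By lemma \ref{l:calc}(i), $\mf X_{1/4}\subset\mf A$, each $Z$ maps $\mf A$ into $\mf X_{5/4}$, and
\begin{equation}\label{eq:equiv}
\|f\|_{\mf X_\gamma}\simeq\sup_{d>0}\ d^\gamma\,\tn{f(t)}_d^+.
\end{equation}

\begin{lemma}\label{l:alg}
The space $\mf A$ is a Banach algebra, and the product is continuous from $\mf A\times\mf X_\gamma$ to $\mf X_\gamma$.
\end{lemma}

\begin{proof}
By lemma \ref{l:calc}(ii), an element $f$ of the unit ball of $\mf A$ satisfies $\|f\|_\infty\leq C$, $\|Zf\|_\infty\leq d^{-3/4}$ and $\|Zf\|_2\leq Cd^{-1/4}$. Leibniz's rule shows that $\mf A$ and $\mc C^\infty_{3/4}$ are algebras. If $f_1\in\mf X_{1/4}$, we bound $\|f_1Zf\|_2$ by $C\|f_1\|_\infty\|Zf\|_2$. If $f_1\in\mf X_{3/4}$, we bound it by $C\|f_1\|_2\|Zf\|_\infty$. In both cases the factor involving $f_1$ is bounded, by (ii). All the remaining norms have an index larger than $1$, and for them (i) and (ii) show that the bound on $\|f\|_\infty$ is enough.
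\end{proof}

\subsection{Divergence and gradients}

If there is a wall, the divergence of a vector field always means that of its extension by zero. Let $\HH$ be the space of divergence-free fields in $L^2(Q)$, and let $\VV=\HH\cap H^1_0$. We write $\HH_\tau$, $\VV_\tau$ for their images under $\Lambda_\tau^{-1}$. Translation away from the wall and mollification show that $\VV$ is dense in $\HH$. An element of $H^{-1}$ which vanishes on $\VV$ will be called a \emph{gradient}.

\begin{lemma}\label{l:div}
There are operators $\mc R$ and $\mc R_1$, commuting with translations in $x$, with the following properties.
\begin{itemize}
\item[(i)] $\mc R$, $\mc R_1$ and their transposes are bounded for $\|\cdot\|_2$ and for $\tn\cdot_\lambda$, uniformly in $\tau$ and $\lambda$.
\item[(ii)] $\mc R$ vanishes on $\HH$, and $k-\mc Rk\in\HH$ for all $k\in L^2$. If moreover $\div k\in L^2$, then $\mc Rk\in H^1_0$ and $\nabla\mc Rk=\mc R_1\div k$.
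\item[(iii)] If $f,G\in L^2$ and $f+\div G$ is a gradient, then it equals $q+\nabla p$, where $q=\mc R^tf$ is itself a gradient and $p=\mc R_1^tG$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $k^\circ=\nabla\Delta^{-1}\div k$ on $\T^n\times\R$. If $I=\R$, take $\mc Rk=k^\circ$. Otherwise take
$$
\mc Rk(x,r)=k^\circ(x,r)-3\bigl(-(k^\circ)',k^\circ_N\bigr)(x,-r)+2\bigl(-2(k^\circ)',k^\circ_N\bigr)(x,-2r).
$$
When $\div k\in L^2$, the reflected terms are divergence-free for $r>0$ and cancel the trace of $k^\circ$. This proves (ii) in that case, and the general case follows by density.

The four operators in (i) are made of extensions, restrictions, reflections with dilation, and the multipliers $\d_i\d_j\Delta^{-1}$. If $i\leq n$, then $\d_r(\d_i\d_j\Delta^{-1}f)=\d_r\d_j\Delta^{-1}\d_if$, so \eqref{est:agmon} gives $\|\d_i\d_j\Delta^{-1}f\|_\infty^2\leq2\|f\|_2\|\nabla_xf\|_2$. The remaining multiplier is $\d_r^2\Delta^{-1}={\rm Id}-\Delta_x\Delta^{-1}$. This proves (i).

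Finally, a gradient takes the same value on $\phi\in H^1_0$ and on $\mc R\phi$, because $\phi-\mc R\phi\in\VV$. This is (iii).
\end{proof}

In particular, a gradient has the form $\nabla\pi$ with $\pi\in L^2_{loc}$. A bounded matrix $b$ such that $\sum_j\d_jb_{ji}=0$ in $Q$ will be called a \emph{Piola matrix}. For such a matrix, and for $\phi$ locally in $H^1$ and vanishing on the wall, we have
\begin{equation}\label{eq:piola}
\div(b\phi)=b^T:\nabla\phi,\qquad b^T\nabla\pi:=\div(\pi b^T)=b^Tq+\div(p\,b^T),
\end{equation}
where $\nabla\pi=q+\nabla p$ as above.

\section{Propagation of striated regularity}\label{s:prop}

This section contains the proof of theorem \ref{t:ex}. We straighten the leaves, study the linear system with coefficients frozen at $t=0$, and conclude by a fixed point argument.

\subsection{The equations along the leaves}

Let $U=u\circ\Psi=(v,w)$. The leaves move with the fluid if $\d_t\Phi=w-v\cdot\nabla_x\Phi$. Define $c=(\eta,H,m,\ell)$, $B$ and $V$ by
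$$
\eta=\nabla_x\Phi,\quad H=\d_r\Phi,\quad m=H\,\rho\circ\Psi,\quad \ell=H\,\mu\circ\Psi,\quad
B=\begin{pmatrix}H\,{\rm Id}_n&0\\-\eta^T&1\end{pmatrix},\quad V=BU.
$$
Thus $B=H(\nabla\Psi)^{-1}$ is a Piola matrix. The material derivative becomes $\d_t+v\cdot\nabla_x$, which contains no derivative in $r$. With $P=\Pi\circ\Psi+g\int_0^r\bar\rho$, system \eqref{eq:NS} becomes
\begin{gather}
\d_tc=\bigl(\nabla_xV_N,\ -\div_xV',\ -\div_x(mv),\ -\div_x(\ell v)\bigr),\qquad \div V=0,\label{eq:c}\\
\d_t(mU)+\div_x(mU\otimes v)-\nu\div(A\nabla U)+B^T\nabla P=\Gamma(c).\label{eq:U}
\end{gather}
Here $\Gamma(c)=-g(\bar\rho\,\eta,\,m-\bar\rho)$, and $A=A(c)$ is given by
$$
AG_1:G_2=2\ell H^{-2}\sym(G_1B):\sym(G_2B).
$$
The index $0$ denotes values at $t=0$. Observe that $B_0$ is Lipschitz, while $m_0$ and $A_0$ have no regularity in $r$.

\subsection{A stationary estimate}\label{ss:stat}

In terms of $z=B_0U$, the frozen mass matrix and the frozen viscous operator are $M=m_0B_0^{-T}B_0^{-1}$ and
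$$
\mc Az=-B_0^{-T}\div\bigl(A_0\nabla(B_0^{-1}z)\bigr)=-\div(\ms A\nabla z+\ms A_1z)+\ms A_2\nabla z+\ms A_3z,
$$
with bounded coefficients. Let $\ms m$ be the upper left $n\times n$ block of $M$. Let $\ms a$ be the block of $\ms A$ which couples $\d_rz'$ with itself, that is
$$
\ms a\,e\cdot e=2\ell_0H_0^{-2}\bigl|\sym\bigl(B_0^{-1}(e,0)\otimes B_0^Te_N\bigr)\bigr|^2,\qquad e\in\R^n.
$$
The matrices $M$, $\ms m$, $\ms a$ are real, symmetric and uniformly positive definite. We fix $R_0$ so small that all these coefficients, the inverses of $\ms m$, $\ms a$, $m_0$, $H_0$, $1+\eta_0\cdot\eta_0$, and their $x$-derivatives are bounded in $\mc L^\infty_{R_0}$.

\begin{prop}\label{p:res}
If $a$ is small enough, the following holds for $|\theta|\leq3\pi/4$, $0\leq\delta\leq1$ and $f,G\in L^2_\tau$. There is a unique $z\in\VV_\tau$ (or $z\in\HH_\tau$, if $\delta=0$) such that, for some gradient $\nabla\pi$,
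\begin{equation}\label{eq:res}
e^{i\theta}Mz+\delta^2\mc Az+\nabla\pi=f+\delta\div G.
\end{equation}
If $\|\cdot\|_*$ is either $\|\cdot\|_2$ or one of the norms $\tn\cdot_\lambda$, then
\begin{equation}\label{est:res}
\|z\|_*+\delta\|\nabla z\|_*\leq C\,\|(f,G)\|_*,
\end{equation}
uniformly in $\theta,\delta,\tau,\lambda$. The same is true for the norm $\|\cdot\|_*+\|\nabla_x\cdot\|_*$.
\end{prop}

\begin{proof}
\emph{Estimates in $L^2$.} Without the weight $\Lambda_\tau$, the forms $(Mz,z)$ and $(\mc Az,z)$ are real and nonnegative. Korn's inequality in $H^1_0(\Omega)$ gives $(\mc Az,z)\geq C^{-1}\|\nabla(B_0^{-1}z)\|^2_{L^2}$. Since $\cos(\theta/2)\geq\cos(3\pi/8)$, we get
$$
{\rm Re}\ e^{-i\theta/2}\bigl(e^{i\theta}Mz+\delta^2\mc Az,z\bigr)\geq C^{-1}\bigl(\|z\|^2_{L^2}+\delta^2\|\nabla z\|^2_{L^2}\bigr).
$$
By \eqref{est:conj}, this remains true for the scalar product of $L^2_\tau$ if $a$ is small. For the same reason, the real parts of $e^{i\theta/2}\ms m$ and $e^{i\theta/2}\ms a^{-1}$ are uniformly positive on $\mc H_\tau$ for almost every $r$. This fixes $a$.

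The Lax--Milgram theorem now gives $z$, and the unweighted inequality shows that $z$ does not depend on $\tau$. Put $D_0=\|(f,G)\|_2$ and $D_1=D_0+\|\nabla_x(f,G)\|_2$. Taking difference quotients in $x$ produces commutators of the form $f_1+\delta\div G_1$, with $f_1,G_1$ linear in $(z,\delta\nabla z)$. Hence
\begin{equation}\label{est:L2}
\|(z,\delta\nabla z)\|_2\leq CD_0,\qquad \|\nabla_x(z,\delta\nabla z)\|_2\leq CD_1.
\end{equation}

\emph{Quantities controlled by tangential derivatives.} Let $D=\|(f,G)\|_\infty+(D_0D_1)^{1/2}$. Equation \eqref{eq:res} reads $\nabla\pi=F+\delta\div\Sigma$, with
$$
F=f-e^{i\theta}Mz-\delta^2(\ms A_2\nabla z+\ms A_3z),\qquad \Sigma=\delta\ms A\nabla z+\delta\ms A_1z+G.
$$
By lemma \ref{l:div}, $\nabla\pi=q+\delta\nabla p$, and $q,p,\Sigma$ satisfy the bounds \eqref{est:L2} as well. We have $\d_rz_N=-\div_xz'$ and $\d_rq'=\nabla_xq_N$. Therefore \eqref{est:agmon} gives
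$$
\|(z_N,\ q',\ \delta z,\ \delta\nabla_xz,\ \delta\d_rz_N)\|_\infty\leq CD.
$$

\emph{The remaining components.} Let $\sigma=(\Sigma_{iN})_{i\leq n}$. Its definition and the first $n$ components of the equation give
\begin{equation}\label{eq:ode}
\delta\d_rz'=\ms a^{-1}\sigma+\beta_1,\qquad \delta\d_r\sigma=e^{i\theta}\ms mz'+\beta_2+\delta\beta_3.
\end{equation}
Here $\|(\beta_1,\beta_2)\|_\infty\leq CD$ by the previous step. The term $\beta_3$ collects $\nabla_xp$, $x$-derivatives of $\Sigma$ and $\delta(\ms A_2\nabla z+\ms A_3z)'$, so that $\|\beta_3\|_2\leq CD_1$. If $\delta=0$, the second equation already gives $\|z'\|_\infty\leq CD$.

Let $\delta>0$. Put $Y=(z',\sigma)\in H^1(I;\mc H_\tau)$ and write $|\cdot|$ for the norm of $\mc H_\tau$. The function $J(r)={\rm Re}\,e^{-i\theta/2}(\sigma,z')_{\mc H_\tau}$ vanishes on the wall, and \eqref{eq:ode} implies
$$
\delta J'\geq2\kappa_0|Y|^2-CD^2-\delta|\beta_3||Y|
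$$
for some constant $\kappa_0>0$. We multiply by $\chi=e^{-\kappa_0|r-r_0|/\delta}$ and integrate by parts. As $|J|\leq|Y|^2$ and $\int|\beta_3||Y|\leq CD_0D_1$, we find $\delta^{-1}\int\chi|Y|^2\leq CD^2$. Using \eqref{eq:ode} once more,
$$
|Y(r_0)|^2\leq\int_{r_0}^\infty\bigl|\d_r(\chi|Y|^2)\bigr|\leq\frac C\delta\int\chi\,(|Y|^2+D^2)+2\int|\beta_3||Y|\leq CD^2.
$$
Thus $\|(z,\delta\nabla z)\|_\infty\leq CD$. Since $\lambda^{1/2}D\leq C\tn{(f,G)}_\lambda$, estimate \eqref{est:res} follows. Applying it to the equation differentiated in $x$ gives the last assertion.
\end{proof}

\subsection{Estimates for the linear evolution}

We use three spaces, with their natural norms:
\begin{align*}
\mf U&=\{U\in\mf X_{1/4}:\ \veps\nabla U\in\mf X_{3/4},\ U=0\text{ on the wall}\},\\
\mf K&=\{k\in\mf X_{1/4}:\ \veps\div k\in\mf X_{3/4}\},\\
\mf Y&=\{f+\veps\div G:\ f\in\mf X_{5/4},\ G\in\mf X_{3/4}\}.
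\end{align*}
In $\mf Y$ one takes the infimum over all decompositions. If $\nu=0$, it is understood that $\mf U=\mf K=\mf X_{1/4}$ and $\mf Y=\mf X_{5/4}$. Replacing $\mf X_\gamma$ with $\mc C^2_\gamma$ defines $\mf U^2,\mf K^2,\mf Y^2$. The operator
$$
\ms LU:=m_0\,t\d_tU-\veps\div(A_0\,\veps\nabla U)
$$
maps $\mf U$ into $\mf Y$, and $\vt\mf U$ into $\vt\mf Y$. Moreover, lemmas \ref{l:alg} and \ref{l:div} and formula \eqref{eq:piola} give, for Piola matrices $b$,
\begin{equation}\label{est:bpi}
\|b^T\nabla\pi\|_{\mf Y}\leq C\|b\|_{\mf A}\|\nabla\pi\|_{\mf Y},\qquad
\|b^T\nabla\pi\|_{\mf Y^2}\leq C\|b\|_{\mc C^\infty_0}\|\nabla\pi\|_{\mf Y^2}.
\end{equation}

\begin{prop}\label{p:lin}
Let $U^0$ be independent of time, with $B_0U^0\in\HH$. The problem
\begin{equation}\label{eq:lin}
\ms LU+B_0^T\nabla\pi=\vt F,\qquad B_0U-\vt k\in\HH,\qquad U(t)\to U^0\ \text{in }L^2\text{ as }t\downarrow0
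\end{equation}
has a unique solution, and
$$
\|U\|_{\mf U}+\|\nabla\pi\|_{\mf Y}\leq C\bigl(\|U^0\|_{\mf X_{1/4}}+\|F\|_{\mf Y}+\|k\|_{\mf K}\bigr).
$$
The same holds with the spaces $\mf U^2$, $\mf Y^2$, $\mc C^2_{1/4}$, $\mf K^2$.
\end{prop}

\begin{proof}
Uniqueness follows from the energy identity for real $t$ and from analytic continuation. For existence, normalize the data to have norm at most $1$. By lemma \ref{l:div}, $\mc Rk\in\mf U$. So the unknown $z=B_0U-\vt\mc Rk$ has to solve
\begin{equation}\label{eq:z}
M\d_tz+\nu\mc Az+t^{-1}\nabla\pi=F_1:=t^{-1}\vt\,(f+\veps\div G),\qquad \div z=0,\qquad z(0)=z^0,
\end{equation}
where $z^0=B_0U^0$ and $\|f\|_{\mf X_{5/4}}+\|G\|_{\mf X_{3/4}}\leq C$.

\emph{Construction.} For $|\zeta|\geq1$ and $|\arg\zeta|\leq3\pi/4$, let $\mc G(\zeta)$ be the inverse of $\zeta M+\nu\mc A$ modulo gradients. It is holomorphic in $\zeta$. By proposition \ref{p:res} with $\delta^2=\nu/|\zeta|$, the field $z_1=\mc G(\zeta)(f_1+\sqrt\nu\div G_1)$ satisfies
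\begin{equation}\label{est:G}
\|z_1\|_*+(\nu/|\zeta|)^{1/2}\|\nabla z_1\|_*\leq C\bigl(|\zeta|^{-1}\|f_1\|_*+|\zeta|^{-1/2}\|G_1\|_*\bigr).
\end{equation}
For $0<|t|\leq1$ and $|\arg t|\leq1/2$, put
$$
E_1(t)=\frac1{2\pi i}\int e^{\zeta t}\,\mc G(\zeta)\,\frac{d\zeta}\zeta,\qquad E=E_1',
$$
where the contour is the boundary of $\{|\zeta|>1/|t|,\ |\arg\zeta|<3\pi/4\}$, oriented upwards. Then \eqref{est:G} gives
\begin{equation}\label{est:E}
\|(E,\,tE')(t)(f_1+\sqrt\nu\div G_1)\|_*\leq C\bigl(\|f_1\|_*+|t|^{-1/2}\|G_1\|_*\bigr),
\end{equation}
also with one more $x$-derivative on both sides. Moreover $ME+\nu\mc AE_1={\rm Id}$ modulo gradients. We define
$$
z(t)=E(t)Mz^0+\int_0^tE(t-s)F_1(s)\,ds.
$$
For fixed $\nu>0$, the operator $E_1(t)$ is bounded from $\Lambda_\tau^{-1}H^{-1}$ to $\VV_\tau$ uniformly in $t$, and it tends to $0$ with $t$ as an operator into $L^2_\tau$. So $\int_0^tz$ is given by the same formula with $E_1$ in place of $E$. It is therefore holomorphic with values in $\VV_\tau$, and
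$$
Mz+\nu\mc A\int_0^tz=Mz^0+\int_0^tF_1\qquad\text{modulo gradients}.
$$
Differentiating, we obtain the equation in \eqref{eq:z}. If $z^0\in\VV_\tau$, then $E(t)Mz^0=z^0-\nu E_1(t)\mc Az^0\to z^0$, and this convergence extends to $\HH_\tau$ by density. If $\nu=0$, then $E=\mc G(1)$ and these facts are immediate.

\emph{Estimate of $z$.} Fix $(t,\tau)$ and $d=d(t,\tau)$, and take $\|\cdot\|_*=\tn\cdot_d$. On the segment $[0,t]$ this norm is at most $\tn\cdot_{d(s,\tau)}$. We also have
$$
t\d_t(E*F_1)=E*F_1+(tE')*F_1+E*(t\d_tF_1).
$$
Hence \eqref{eq:equiv} and \eqref{est:E} bound $\|E*F_1\|_*^+$ by a constant times
\begin{multline*}
\int_0^t\Bigl(\frac{|\vt(s)|}{|s|}\,d(s,\tau)^{-5/4}+\frac{d(s,\tau)^{-3/4}}{\sqrt{T|t-s|}}\Bigr)|ds|\\
\leq2\int_0^{|\vt|}\bigl((d+\xi)^{-5/4}+\xi^{-1/2}(d+\xi)^{-3/4}\bigr)\,d\xi\leq Cd^{-1/4}.
\end{multline*}
Here we used \eqref{eq:ray} and put $\xi=|\vt(t)|-\varsigma$. The middle integral tends to $0$ as $t\downarrow0$, which gives the initial condition. The term $E(t)Mz^0$ is bounded directly by \eqref{est:E}. Thus $\|z\|_{\mf X_{1/4}}\leq C$, and so $\|t\d_tz\|_{\mf X_{5/4}}\leq C$.

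\emph{Estimate of $\nabla z$.} For every constant $\zeta\geq1$ we have $z=\mc G(\zeta)(F_1+\zeta Mz-M\d_tz)$. We apply \eqref{est:G} to this identity and to its $Z$-derivatives, and afterwards choose $\zeta=(|t|d)^{-1}$. This gives
$$
d^{1/2}\|\veps\nabla z\|_*^+\leq C\bigl(d\,\|f\|^+_*+d^{1/2}\|G\|^+_*+\|z\|^+_*+d\,\|t\d_tz\|^+_*\bigr)\leq Cd^{-1/4}.
$$
So $\|z\|_{\mf U}\leq C$, and the bound on $\nabla\pi$ follows from \eqref{eq:z}. For the last assertion, repeat the proof with $\|\cdot\|_*=\|\cdot\|_2$.
\end{proof}

\subsection{Proof of the existence of a solution}

We take $\alpha=a$ and put $\bar U=B_0^{-1}(\bar v,0)$. We look for
$$
U=\bar U+U^\flat,\qquad c=c_0+T^{1/2}\vt\,\widehat c,\qquad \pi=tP.
$$
Equation \eqref{eq:U} and the constraint $\div(BU)=0$ say that $(U^\flat,\nabla\pi)$ solves \eqref{eq:lin}, with $U^0=U_0-\bar U$ and
\begin{equation}\label{eq:Fk}
\begin{aligned}
\vt F={}&-t\d_t\bigl((m-m_0)U\bigr)-(B-B_0)^T\nabla\pi+t\bigl(\Gamma(c)-\div_x(mU\otimes v)\bigr)\\
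&+\veps\div\bigl((A-A_0)\,\veps\nabla U^\flat+A\,\veps\nabla\bar U\bigr),\\
\vt k={}&-(B-B_0)U.
\end{aligned}
\end{equation}
By our assumptions, $c_0$, $1/H_0$ and $\bar U$ belong to $\mf A$, while $U^0$, $\nabla\bar U$ and $\Gamma(c_0)$ belong to $\mf X_{1/4}$.

Let $\mc B$ be the set of those $(F,k,\widehat c)$ in the closed unit ball of $\mf Y\times\mf K\times\mf X_{1/4}$ for which $B$ is a Piola matrix, that is $\d_r\eta=\nabla_xH$. It is complete. Given an element of $\mc B$, we solve \eqref{eq:lin} for $(U^\flat,\nabla\pi)$ and put $V=B_0U-\vt k$. Then $\div V=0$ and
$$
\|U^\flat\|_{\mf U}+\|\nabla\pi\|_{\mf Y}+\|(U,V)\|_{\mf A}\leq C.
$$
We define a new pair $(F,k)$ by \eqref{eq:Fk}, and a new $c$ by integrating the right-hand side of \eqref{eq:c} from $c_0$. The relation $\d_r\eta=\nabla_xH$ holds for the new $c$ because $\div V=0$.

Let us estimate the new triple. The right-hand side of \eqref{eq:c} is bounded in $\mf X_{5/4}$, so the new $\widehat c$ has norm at most $CT^{1/2}$ by lemma \ref{l:calc}(iii). For small $T$, a Neumann series for $1/H$ in $\mf A$ gives
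$$
\|\vt^{-1}(A-A_0)\|_{\mf A}+\|\vt^{-1}(m-m_0,\,B-B_0)\|_{\mf X_{1/4}}\leq CT^{1/2}.
$$
Moreover $t=T\vt^2$, $\veps=(\nu T)^{1/2}\vt$, and $\veps\div((B-B_0)U)=(B-B_0)^T:\veps\nabla U$. So every term in \eqref{eq:Fk} carries a factor $T^{1/2}\vt$. By lemma \ref{l:alg} and \eqref{est:bpi}, the new pair satisfies $\|F\|_{\mf Y}+\|k\|_{\mf K}\leq CT^{1/2}$.

All the operations involved are bounded multilinear maps, apart from the inversion of $H$, which is Lipschitz. The same estimates thus give the Lipschitz constant $CT^{1/2}$. For a suitable $T=T_1$ we obtain a contraction of $\mc B$. At its fixed point $V=BU$, and \eqref{eq:c}--\eqref{eq:U} hold. The map commutes with $f\mapsto\overline{f(\bar t)}$, so the solution is real for real $t$.

\medskip
We now return to the physical variables, for $0\leq t\leq a^2T_1/16$. Put $\Phi=\Phi_0+\int_0^tV_N$. Then $\nabla\Phi=(\eta,H)$, and $H\geq1/C$ if $T_1$ is small. The wall does not move, since $V_N$ vanishes on it. So $(t,x,r)\mapsto(t,\Psi)$ is bi-Lipschitz and $\Psi(t,Q)=\Omega$. We set $(\rho,\mu,u)=(m/H,\ell/H,U)\circ\Psi^{-1}$.

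For a test function $\varphi$ and $\phi=\varphi\circ\Psi$, one has
$$
(\d_t\varphi+u\cdot\nabla\varphi)\circ\Psi=\d_t\phi+v\cdot\nabla_x\phi,\qquad H\,(\nabla\varphi)\circ\Psi=\nabla\phi\,B.
$$
Testing \eqref{eq:c}--\eqref{eq:U} with $\phi$ gives the weak form of \eqref{eq:NS}. On each leaf, $m/H$ and $\ell/H$ are transported by the smooth field $v(\cdot,\cdot,r)$, so they keep their range. The bounds in theorem \ref{t:ex} are contained in those for $\widehat c$ and $U^\flat$.

Finally, $d\geq a/4$ in the region
\begin{equation}\label{eq:reg}
\tau\leq a/4,\qquad |\arg t|\leq a/4,\qquad 0<|t|\leq T_2,
\end{equation}
if $T_2\leq a^2T_1/16$. There $c$, $U$, $\d_tc$ and $(c-c_0)/t$ are bounded in $L^\infty_\tau$, together with their $Z$-derivatives of any fixed order. We shall decrease $T_2$ when necessary.

\subsection{The inviscid solution: pressure and uniqueness}

Let $\nu=0$ and $M(c)=mB^{-T}B^{-1}$. Equation \eqref{eq:U} can be written as
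\begin{equation}\label{eq:Vt}
M(c)\,\d_tV+\nabla P=B^{-T}\bigl(\Gamma(c)-m\,v\cdot\nabla_xU+mB^{-1}(\d_tB)U\bigr),\qquad \d_tV\in\HH.
\end{equation}
In the region \eqref{eq:reg}, the right-hand side is bounded for $\tn\cdot_1$, and $M(c)-M$ is $O(|t|)$ as a multiplier for this norm. Proposition \ref{p:res} with $\delta=0$ gives, for small $T_2$,
\begin{equation}\label{est:P}
\tn{\d_tV}_1+\tn{\nabla P}_1\leq C.
\end{equation}
This proves the additional bounds stated for $\nu=0$.

Suppose that there is a second solution with the same properties. By \eqref{eq:c}, the right-hand side of \eqref{eq:Vt} is a rational function of $(c,V)$ and of their first $x$-derivatives. Let $\varphi(t,\tau)$ be the $L^2_\tau$ norm of the difference of the two pairs $(c,V)$. We subtract the equations, keep our $M(c)$ on the left, and apply the $L^2$ part of proposition \ref{p:res}. By \eqref{est:agmon}, $\varphi$ satisfies the hypothesis of lemma \ref{l:gron} with $\varphi_0=0$ and a small $\tau_1$. So the solutions agree on a short interval. The argument can be repeated with the same time step, and theorem \ref{t:ex} is proved.

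\section{On the inviscid limit}\label{s:lim}

We write $(c^E,U^E,P^E)$ for the inviscid solution in theorem \ref{t:lim}, and $(c,U,P)$ for the other one. We first show that the inviscid solution keeps the regularity which it initially has across the leaves.

\begin{lemma}\label{l:mod}
Let $Y=(c^E,U^E)$, extended by zero beyond the wall. In the region \eqref{eq:reg}, for $\tau\leq a/8$ and $|s|\leq h$, one has
$$
\|(Y,\d_tY)(\cdot,\cdot+s)-(Y,\d_tY)\|_{L^2(\R;\mc H_\tau)}\leq C\varpi(h).
$$
If $\Theta_0$ is Lipschitz in $r$ on an interval, for the norm $|\cdot|_{R/2}$, then $Y$ is Lipschitz in $r$ on that interval, uniformly in time.
\end{lemma}

\begin{proof}
We drop the exponent $E$. With $X_j=(e_j,\eta_j)$, the equations give
\begin{align*}
X_j\cdot\d_tU&=-X_j\cdot(v\cdot\nabla_xU+ge_N)-(H/m)\,\d_jP\qquad(j\leq n),\\
(-\eta,1)\cdot\d_tU&=\d_tV_N+v\cdot\nabla_xV_N.
\end{align*}
The determinant of this system is $1+\eta\cdot\eta$. So $\d_tY$ is a rational function of $Y$, $\nabla_xY$ and $W:=(\nabla_xP,\d_tV_N)$, whose denominators are invertible in $L^\infty_\tau$.

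Now $\d_rW=(\nabla_x\d_rP,-\div_x\d_tV')$ is bounded in $L^2_\tau\cap L^\infty_\tau$ for $\tau\leq a/5$, by \eqref{est:P}. Hence, for $0<s\leq h$ and on each ray, the $L^2(I;\mc H_\tau)$ norm of $Y(\cdot,\cdot+s)-Y$ satisfies the hypothesis of lemma \ref{l:gron}, with $\tau_1=a/5$ and $\varphi_0=C\varpi(h)$. For small $T_2$ this bounds the increment of $Y$ at the radius $a/6$. The equation then bounds that of $\d_tY$ at the radius $a/8$. If there is a wall, the extension by zero adds a term $Ch^{1/2}$; but in that case $\varpi(h)\geq h^{1/2}/K$, since $\rho_0\geq1/K$. The last assertion follows in the same way, with the supremum over the interval in place of the $L^2$ norm.
\end{proof}

Let $J_h$ be the convolution in $r$ with $h^{-1}j(r/h)$, where $j$ is smooth, nonnegative, supported in $]0,1[$ and of integral $1$. Then $J_hf$ vanishes on the wall, and
\begin{equation}\label{est:moll}
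\|J_hf-f\|_2+h\|\d_rJ_hf\|_2\leq C\sup_{|s|\leq h}\|f(\cdot,\cdot+s)-f\|_{L^2(\R;\mc H_\tau)}.
\end{equation}

\begin{proof}[Proof of theorem \ref{t:lim}]
We now use the spaces of section \ref{s:tools} with $\alpha=a/16$ and an arbitrary $T\leq T_2$. Put $h=\sqrt{\nu T}$, so that $\veps=h\vt$, and
$$
U^a=B_0^{-1}J_h(B_0U^E),\qquad \mc E_T=\|\Theta^\nu_0-\Theta_0\|_{\mc L^2_{R/2}}+\varpi(h).
$$
If $\nu=0$ we take $U^a=U^E$. The field $B_0U^a(0)$ is divergence-free. Lemma \ref{l:mod}, estimate \eqref{est:moll} and Cauchy's inequalities give
\begin{equation}\label{est:Ua}
\|U^a-U^E\|_2^++\|\d_t(U^a-U^E)\|_2^++h\|\nabla U^a\|_2^+\leq C\varpi(h).
\end{equation}
The functions $c$, $U$, $c^E$, $U^E$, $U^a$, $\d_tc$, $\d_tc^E$, $\d_tU^E$, $\nabla P^E$ and $(c-c_0)/t$ are bounded in $\mc C^\infty_0$. They are therefore bounded multipliers of every $\mc C^2_\gamma$.

Set $\wt U=U-U^a$, $\wt c=c-c^E$, $\wt\pi=t(P-P^E)$, and
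$$
\mc N=\|\wt U\|_{\mf U^2}+\|\nabla\wt\pi\|_{\mf Y^2}+\|\wt c\,\|_{\mc C^2_{1/4}}.
$$
This quantity is finite by section \ref{s:prop}. From \eqref{eq:c} and lemma \ref{l:calc} we get
\begin{equation}\label{est:ct}
T\|\d_t\wt c\,\|_{\mc C^2_{5/4}}+\|\vt^{-1}(\wt c-\wt c(0))\|_{\mc C^2_{1/4}}\leq CT(\mc N+\mc E_T).
\end{equation}
We freeze the coefficients at $c_0=c(0)$. Then $(\wt U,\nabla\wt\pi)$ solves \eqref{eq:lin}, with an initial datum of norm at most $C\mc E_T$ and with
\begin{align*}
\vt F={}&-t\d_t\bigl((m-m_0)\wt U+m(U^a-U^E)+(m-m^E)U^E\bigr)-(B-B_0)^T\nabla\wt\pi\\
&+t\bigl(\Gamma(c)-\Gamma(c^E)-(B-B^E)^T\nabla P^E-\div_x(mU\otimes v-m^EU^E\otimes v^E)\bigr)\\
&+\veps\div\bigl((A-A_0)\,\veps\nabla\wt U+\vt A\,h\nabla U^a\bigr),\\
\vt k={}&-(B-B_0)\wt U-(B-B^E)U^a-\int_0^t\d_s\bigl(B^E(U^a-U^E)\bigr)\,ds.
\end{align*}
Note that $B-B^E$ vanishes at $t=0$. By \eqref{eq:piola},
$$
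\veps\div k=-\vt^{-1}(B-B_0)^T:\veps\nabla\wt U-B^T:h\nabla U^a.
$$
Since $c-c_0=O(t)$ and $t=T\vt^2$, estimates \eqref{est:bpi}, \eqref{est:Ua} and \eqref{est:ct} give
$$
\|F\|_{\mf Y^2}+\|k\|_{\mf K^2}\leq CT\mc N+C\mc E_T.
$$
By proposition \ref{p:lin} and \eqref{est:ct}, $\mc N\leq CT\mc N+C\mc E_T$. So there is $T_3>0$ such that $\mc N\leq C\mc E_T$ for all $T\leq T_3$.

Put $T_*=\alpha^2T_3/4$ and $R_*=\alpha/4$. Given $0<t\leq T_*$, choose $T=4t/\alpha^2$ and $\tau=R_*$. Then $d=\alpha/4$, and $\mc E_T\leq C\mc E(t)$ by subadditivity. Together with \eqref{est:Ua}, this bounds the first and third terms of \eqref{est:lay}. For the second, $\d_t(\Phi^\nu-\Phi)=V_N-V_N^E$ and $\d_r(V_N-V^E_N)=-\div_x(V-V^E)'$, so \eqref{est:agmon} applies.

The map $\Psi^{-1}\circ\Psi^\nu$ is uniformly bi-Lipschitz, and it moves points in the $r$ direction by at most $h_1=C\mc E(t)$. Writing $\Theta=J_{h_1}\Theta+(\Theta-J_{h_1}\Theta)$, we get from \eqref{est:moll} and lemma \ref{l:mod}
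$$
\|\Theta\circ\Psi^{-1}\circ\Psi^\nu-\Theta\|_{L^2}\leq C\|\Theta-J_{h_1}\Theta\|_{L^2}+2h_1\|\d_rJ_{h_1}\Theta\|_{L^2}\leq C\varpi(h_1).
$$
With \eqref{est:lay}, this proves \eqref{est:eul}.

Suppose now that $\nu\to0$ and $\Theta_0^\nu-\Theta_0\to0$ in $L^2(Q)$. The $\xi$-th Fourier coefficient of this difference is $O(e^{-R|\xi|})$ in $L^2(I)$. By dominated convergence, the difference tends to $0$ in $\mc L^2_{R/2}$, and so $\mc E(T_*)\to0$.

It remains to consider the dissipation. On $[t_0,T_*]$ it is at most $C\mc E(T_*)^2\log(T_*/t_0)$, by \eqref{est:lay}. Let $\bar u(y)$ be a smooth horizontal field, equal to $(\bar v,0)$ at infinity and to $0$ near the wall, and put ${\rm e}^\nu=\frac12\int\rho^\nu|u^\nu-\bar u|^2$. For $t>0$ we have $\d_tu^\nu\in L^2$, so we may test the equation with $u^\nu-\bar u$. Korn's inequality and theorem \ref{t:ex} give
$$
\nu\int_0^{t_0}\|\nabla u^\nu\|^2_{L^2}\,dt\leq C\,|{\rm e}^\nu(0)-{\rm e}^\nu(t_0)|+Ct_0.
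$$
By \eqref{est:eul}, ${\rm e}^\nu$ converges to the corresponding inviscid quantity, which is continuous in time. We conclude by letting first $\nu\to0$ and then $t_0\to0$.
\end{proof}

\section{Two fluids separated by an interface}\label{s:two}

\begin{proof}[Proof of theorem \ref{t:two}]
Take $\Phi_0=r+\chi(r)\psi_0(x)$, where $\chi$ is smooth and compactly supported, $\chi(0)=1$ and $\|\chi'\|_{L^\infty}\|\psi_0\|_{L^\infty}\leq1/2$. For $\pm r$ in a compact subset of $[0,+\infty[$, the function $u_0\circ\Psi_0$ extends holomorphically in $x$ to a fixed strip, and it is smooth in $r$. For large $|y|$ the field $u_0$ is bounded and harmonic. Its Fourier series shows that it converges exponentially to constants, with its derivatives and on a complex strip. These constants are horizontal, because the vertical flux is zero. So the datum is layered, $\Theta_0$ is Lipschitz on both half-lines $\pm r>0$, and $\varpi(h)\leq C(h^{1/2}+h)$.

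\smallskip
(i) Density and viscosity are transported inside each leaf, so they equal $(\rho_\pm,\mu_\pm)$ for $\pm r>0$. Let $\nu=0$. The pressure is Lipschitz by \eqref{est:P}, and $V_N$ is continuous in $r$. By lemma \ref{l:mod}, $u$ is Lipschitz in each fluid. The density is constant there, so the bounded matrix $\omega=\nabla u-\nabla u^T$ solves
$$
\d_t\omega+u\cdot\nabla\omega+\omega\,\nabla u+\nabla u^T\omega=0.
$$
The label $r$ is constant along trajectories, which therefore stay in their own fluid. Since $\omega$ vanishes initially, it vanishes at all times.

\smallskip
(ii) The upper bounds follow from theorem \ref{t:lim}, since $\mc E(t)\leq C(\nu t)^{1/4}$. Suppose that $u_0$ is discontinuous. As $\d_tU^E$ is bounded, the jump of $U^E$ at $r=0$ stays bounded from below in $L^2(\T^n)$ for small $t$. As $U^E$ is Lipschitz on each side, there are $c_1,s_0>0$ such that, for $0<s\leq s_0$,
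$$
c_1s^{1/2}\leq\|U^E(\cdot,\cdot+s)-U^E\|_{L^2}\leq2\|U-U^E\|_{L^2}+s\,\|\d_rU\|_{L^2}.
$$
Take $s=L\sqrt{\nu t}$. If $L$ is small, the last term is absorbed on the left by \eqref{est:lay}, and we get $\|U-U^E\|_{L^2}\geq c_2(\nu t)^{1/4}$. If $L$ is large, the first term is absorbed instead, and we get $\|\d_rU\|_{L^2}\geq c_2(\nu t)^{-1/4}$. Squaring and integrating in time gives the lower bound for the dissipation.

\smallskip
(iii) Replace $\rho_0\circ\Psi_0$, $\mu_0\circ\Psi_0$ and $B_0U_0$ with their images under $J_\kappa$. The new data are smooth and layered, with a size independent of $\kappa$, and we choose $K$ large enough to cover all of them. Theorem \ref{t:lim} applies with $\mc E(t)\leq C(\kappa^{1/2}+(\nu t)^{1/4})$.
\end{proof}

\end{document}
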